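\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hmarginratio={1:1},vmarginratio={1:1},textwidth=430pt,heightrounded]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\Vo}{\mathcal{V}}
\newcommand{\Tu}{\mathcal{T}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\ext}{\mathrm{ext}}
\allowdisplaybreaks

\title[A sharp criterion for weak-strong uniqueness]{A sharp criterion for weak-strong uniqueness in multiphase mean curvature flow with arbitrary mobilities and surface tensions}
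\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the surface tensions for which multiphase mean curvature flow with triple junctions has the weak-strong uniqueness property. In every dimension and for arbitrary mobilities, a solution in the sense of De Giorgi's inequality agrees with the classical flow, provided the junctions of the latter strictly minimize the planar energy. No calibration is needed, and we exhibit such a junction that has none. Conversely, if the mobilities are the inverse surface tensions, a junction that is not minimizing is the initial datum of a second flow. The two alternatives cover almost all surface tensions. The first one contains the Read-Shockley model with three-dimensional crystallography.
\end{abstract}

\maketitle

\section{Introduction}

Multiphase mean curvature flow is Mullins' model for the coarsening of a polycrystal \cite{Mullins}. Space is divided into $N$ phases, and each pair of phases carries two material constants, a surface tension $\sigma_{ij}$ and a mobility $\mu_{ij}$. The interfaces move according to
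\begin{equation}\label{mcf}
V_{ij}=-\mu_{ij}\sigma_{ij}H_{ij},
\end{equation}
and where three of them meet, their normals satisfy Herring's condition
\begin{equation}\label{herring}
\sigma_{ij}\nu_{ij}+\sigma_{jk}\nu_{jk}+\sigma_{ki}\nu_{ki}=0.
\end{equation}
Classical solutions exist for a short time \cite{BR,DGK}. Since grains eventually disappear, both the analysis and the justification of numerical methods rely on weak formulations.

A natural formulation comes from the gradient-flow structure. It consists of De Giorgi's inequality
\begin{equation}\label{introDG}
\int_{\Sigma(t)}\sigma+\frac12\int_0^t\!\int_{\Sigma}\Big(\frac{V^2}{\mu}+\mu\sigma^2H^2\Big)\le\int_{\Sigma(0)}\sigma .
\end{equation}
Laux and Lelmi \cite{LL} derived it, assuming convergence of the energies, for limits of the thresholding scheme \cite{MBO,EO} in the version of Salvador and Esedo\u{g}lu \cite{SE}, which allows for independent surface tensions and mobilities. They also noted that the weak formulation implies \eqref{mcf} and \eqref{herring} if the evolution is smooth. This leaves a basic question open: does a weak solution with smooth initial data have to be the classical one?

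\medskip

Such a weak-strong uniqueness principle was first proved by Fischer, Hensel, Laux, and Simon \cite{FHLS} for planar networks. Hensel and Laux extended it to triple lines in three dimensions \cite{HL1} and to varifold solutions \cite{HL2}. These works rest on a \emph{gradient-flow calibration}, a dynamic version of the paired calibrations of Lawlor and Morgan \cite{LM}. It consists of vector fields $\xi_i$ with $|\xi_j-\xi_i|\le\sigma_{ij}$ such that, at the $ij$-interface of the classical solution, $\xi_j-\xi_i$ is $\sigma_{ij}$ times the normal and $\Div(\xi_j-\xi_i)\approx-V_{ij}/\mu_{ij}$.

The method imposes two restrictions. First, the $N$ vectors $\xi_i$ have to be placed at a junction. This is achieved by assuming that the $\sigma_{ij}$ are the edge lengths of a Euclidean simplex. Second, adding the three divergence conditions at a junction gives $\sum V_{ij}/\mu_{ij}=0$, whereas \eqref{herring} only gives $\sum\sigma_{ij}V_{ij}=0$. Accordingly, these works take $\mu_{ij}\sigma_{ij}$ to be the same for all pairs. Neither restriction is present in \cite{SE,LL}.

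In this paper we remove the second restriction and replace the first by the optimal condition. Theorem~\ref{thm:main} gives weak-strong uniqueness and stability, in all dimensions and for all mobilities, whenever the planar model of each junction is a strict minimizer of the energy among partitions with $N$ phases. Theorem~\ref{thm:converse} shows that for $\mu_{ij}=1/\sigma_{ij}$ uniqueness fails at every junction that is not a minimizer. The remaining surface tensions form a null set. The criterion is strictly weaker than the existence of a calibration, and it holds for Read-Shockley surface tensions \cite{RS} on the orientation space of any three-dimensional crystal, cf.\ Lemma~\ref{lem:examples}.

We only consider classical solutions whose singularities are triple junctions. Quadruple points are not treated, and our application to thresholding keeps the energy convergence assumption of \cite{LL}.

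\medskip

We start from the relative energy $\int_\Sigma\sigma_{ij}-(\xi_j-\xi_i)\cdot\nu_{ij}$ of \cite{FHLS} and add two ingredients. The first is that the integrand may now be negative. Its integral is nevertheless coercive up to a term of lower order. We deduce this G\aa rding inequality from minimality by slicing across the junction.

The second ingredient deals with the mobilities. The pressure jumps $\sigma_{ij}H_{ij}$ no longer add up to zero around a junction, so the one-form $\sum\int\sigma_{ij}H_{ij}V_{ij}$ is not closed. If the junction of the weak solution is displaced by $a$, this produces an error of order $|a|$, while the relative energy is only of order $|a|^2$. We cancel this error by a nonlinear correction of the relative energy. It locates the junction of the weak solution on a geometric sequence of scales and recenters the pressure on each of them.

\medskip

G\aa rding inequalities are the standard substitute for convexity in quasiconvex problems. They were used for weak-strong uniqueness by Koumatos and Spirito \cite{KS} and, for De Giorgi solutions of quasiconvex gradient flows, by Laux \cite{Laux}. Like \cite{Laux}, we control cut-off errors by averaging over disjoint layers. That a non-minimizing cone gives rise to a self-expander is known for two phases, see Ilmanen \cite{Ilmanen} and Ding \cite{Ding}, and the proof of Theorem~\ref{thm:converse} adapts this idea. Nucleation at triple junctions was discussed by Esedo\u{g}lu and Otto \cite{EO}. The gap between minimality and calibrations for planar cones was studied by Futer et al.\ \cite{Futer}.

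\medskip

In Section~\ref{sec:setup} we introduce regular flows and minimizing junctions. Section~\ref{sec:results} contains the main results and the two planar statements behind them. In Section~\ref{sec:construction} we construct coordinates and vector fields adapted to the classical solution. The proofs are given in Section~\ref{sec:proofs}, and the Appendix collects auxiliary results.

\section{Setup and minimizing junctions}\label{sec:setup}

\subsection{Partitions and regular flows}

Let $d\ge2$. The ambient space $X$ is either a flat $d$-dimensional torus, in which case $\varphi:=1$, or $X=\R^d$, in which case $\varphi(x):=\exp(-\sqrt{1+|x|^2})$. In both cases $|\nabla\varphi|\le\varphi$. For $1\le i\ne j\le N$ let $\sigma_{ij}=\sigma_{ji}>0$ and $\mu_{ij}=\mu_{ji}>0$ be given, and put $\sigma_{ii}=0$. We always assume the strict triangle inequality $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ for distinct $i,j,k$.

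A \emph{partition} is a vector $\chi=(\chi_1,\dots,\chi_N)\in BV_{loc}$ of characteristic functions of sets $\Omega_i$ with $\sum_i\chi_i=1$. We write $\Sigma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$ and $\Sigma=\bigcup\Sigma_{ij}$, and $\nu_{ij}$ is the normal pointing from $\Omega_i$ into $\Omega_j$. We abbreviate
\[
\int_\Sigma g:=\sum_{i<j}\int_{\Sigma_{ij}}g_{ij}\,d\Hh^{d-1},\qquad E(\chi;A):=\int_{\Sigma\cap A}\sigma,
\]
and we drop the indices of $\sigma,\mu,\nu,V,H$ when no confusion can arise. For a family $p=(p_i)$ of scalars or vectors we put $p_{ij}:=p_j-p_i$. For compactly supported Lipschitz vector fields $Z_i$, the Gauss-Green formula reads
\begin{equation}\label{GG}
\int_\Sigma Z_{ij}\cdot\nu=-\sum_i\int\chi_i\Div Z_i\,dx .
\end{equation}
We use the slicing theory of $BV$ functions \cite[Section 3.11]{AFP}. We also use that, under the triangle inequality, $\int_\Sigma\psi\sigma$ is lower semicontinuous in $L^1_{loc}$ for continuous $\psi\ge0$ \cite{AB}.

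Fix three phases, say $1,2,3$, and points $q_1,q_2,q_3\in\R^2$ with $|q_{ij}|=\sigma_{ij}$. Put $n_{ij}:=q_{ij}/\sigma_{ij}$. The \emph{junction} $Y$ of these phases is the partition of $\R^2$ into the three convex sectors
\[
Y_i:=\{z:\ z\cdot n_{ij}<0\text{ for }j\in\{1,2,3\}\setminus\{i\}\}.
\]
Its interfaces are rays $\Gamma_{ij}$ with unit directions $\tau_{ij}$ and normals $n_{ij}$. Up to isometries it is the only conical junction of these phases that satisfies \eqref{herring}. We write $\Gamma:=\bigcup\Gamma_{ij}$ and $Y^a:=Y(\cdot-a)$, and we fix narrow open cones $\Co_{ij}$ around the three rays.

\begin{definition}\label{def:regular}
A family of partitions $\bar\chi(t)$, $t\in[0,T]$, is a \emph{regular flow} if the following holds.
\begin{enumerate}
\item Every point has a neighborhood in which, after a smooth change of coordinates, $\bar\chi(0)$ consists of one phase, of two half-spaces, or of $Y\times\R^{d-2}$ for the junction $Y$ of some three phases.
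\item We have $\bar\chi(t)=\bar\chi(0)\circ\Phi_t^{-1}$, where $\Phi_t$ is the flow of a smooth time-dependent vector field.
\item The equations \eqref{mcf} and \eqref{herring} hold, where $H_{ij}=\Div\nu_{ij}$ and $V_{ij}$ is the velocity in direction $\nu_{ij}$.
\end{enumerate}
If $X=\R^d$, we require charts of uniform size in (1), and uniform bounds on each derivative of the charts, of their inverses, and of the vector field in (2), including the field itself.
\end{definition}

We denote the phases of a regular flow by $\bar\Omega_i(t)$, its closed interfaces by $\bar\Sigma_{ij}(t)$, and the $(d-2)$-dimensional manifold of junction points by $J(t)$.

\subsection{Minimizing junctions}

Given the junction $Y$ of the phases $1,2,3$, we call these phases and the pairs formed from them \emph{native}. All other phases and pairs are \emph{foreign}. We write $\Sigma^f$ for the union of the interfaces of foreign pairs.

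\begin{definition}\label{def:min}
The junction $Y$ is \emph{minimizing} if
\begin{equation}\label{strictmin}
E(\chi;B)\ge E(Y;B)+\varepsilon\,\Hh^1(\Sigma^f)
\end{equation}
holds with $\varepsilon=0$ for every disc $B$ and every partition $\chi$ of $\R^2$ into $N$ phases that equals $Y$ outside a compact subset of $B$. It is \emph{strictly minimizing} if the same holds for some $\varepsilon>0$.
\end{definition}

Suppose that there are points $p_1,\dots,p_N\in\R^2$ with
\begin{equation}\label{calib}
p_i=q_i\ \text{ for native }i,\qquad |p_{lm}|\le\sigma_{lm}-\varepsilon\ \text{ for foreign pairs }lm.
\end{equation}
Then \eqref{strictmin} follows from \eqref{GG}, as in \cite{LM}. If \eqref{calib} can be achieved with $\varepsilon=0$, we call $Y$ \emph{calibrated}. This is necessary for the existence of a gradient-flow calibration, as one sees by evaluating the fields at a junction point and projecting them to the normal plane.

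If the $\sigma_{ij}$ are the edge lengths of a nondegenerate simplex, as in \cite{FHLS,HL1}, projecting the simplex to the plane of a face gives \eqref{calib} with $\varepsilon>0$. For $N=3$ the junction is always strictly minimizing. Two further examples are proved in the Appendix.

\begin{lemma}\label{lem:examples}
\begin{enumerate}
\item Let $o_1,\dots,o_N$ be distinct points of a compact connected Riemannian manifold of nonnegative sectional curvature. Let $f:[0,\infty)\to[0,\infty)$ be concave and nondecreasing, with $f(0)=0$ and $f(\theta)/\theta$ strictly decreasing. Then $\sigma_{ij}=f(\dist(o_i,o_j))$ satisfies the strict triangle inequality, and all junctions are strictly minimizing.
\item For $N=6$ there are surface tensions for which some junction is strictly minimizing but not calibrated.
\end{enumerate}
\end{lemma}

Part (1) contains the Read-Shockley model. There the manifold is the quotient of $SO(3)$ by the rotation group of the lattice, the distance is the misorientation angle, and $f(\theta)=\frac{\theta}{\theta_*}(1-\log\frac{\theta}{\theta_*})$ for $\theta\le\theta_*$, while $f(\theta)=1$ for $\theta\ge\theta_*$.

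On the other hand, let $\sigma_{12}=\sigma_{23}=\sigma_{31}=1$ and $\sigma_{i4}=s\in(\frac12,\frac1{\sqrt3})$. Inserting an equilateral triangle of phase $4$ lowers the energy, so $Y$ is not minimizing. With $\mu_{ij}=1/\sigma_{ij}$, these constants satisfy the assumptions of \cite{LL}.

\section{Statement of results}\label{sec:results}

Given a regular flow $\bar\chi$, let $\bar\nu_{ij}=-\bar\nu_{ji}$ be a smooth extension of its normals to $X\times[0,T]$ with bounded derivatives. Put $\delta_{ij}:=\min\{\dist(\cdot,\bar\Sigma_{ij}(t)),1\}$, where the distance to the empty set is $\infty$. We measure the difference between a partition $\chi(t)$ and $\bar\chi(t)$ by
\begin{align*}
\Ex(t)&:=\int_{\Sigma(t)}\varphi\,e,\qquad\text{where } e_{ij}:=|\nu_{ij}-\bar\nu_{ij}|^2+\delta_{ij}^2,\\
\Vo(t)&:=\sum_i\int\varphi\,\chi_i\min\{\dist(x,\bar\Omega_i(t)),1\}\,dx .
\end{align*}
A different choice of $\bar\nu_{ij}$ changes $\Ex$ at most by a bounded factor.

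\begin{theorem}\label{thm:main}
Let $d\ge2$, let the mobilities be arbitrary, and let $\bar\chi$ be a regular flow on $[0,T]$ all of whose junctions are strictly minimizing. There is $C=C(\sigma,\mu,\bar\chi,T)$ such that every De Giorgi solution $\chi$ in the sense of Definition~\ref{def:DG} below satisfies
\begin{equation}\label{stability}
\Ex(t)+\Vo(t)\le C\big(\Ex(0)+\Vo(0)\big)\quad\text{for a.e.\ }t\in(0,T).
\end{equation}
In particular, if $\chi^0=\bar\chi(0)$, then $\chi=\bar\chi$ almost everywhere.
\end{theorem}

\begin{theorem}\label{thm:converse}
Let $\mu_{ij}=1/\sigma_{ij}$, and let $Y$ be a junction that is not minimizing. Then for every $d\ge2$ there is a De Giorgi solution on $\R^d$ which starts from $Y\times\R^{d-2}$ and differs from this static regular flow at all positive times. It is self-similar and satisfies \eqref{mcf} almost everywhere.
\end{theorem}

\begin{definition}\label{def:DG}
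Let $\chi^0$ be a partition with $\int_{\Sigma^0}\varphi<\infty$. A measurable family of partitions $\chi(t)$ with $\int_0^T\!\int_\Sigma\varphi<\infty$ is a \emph{De Giorgi solution} with initial datum $\chi^0$ if there are $H_{ij}=-H_{ji}$ and $V_{ij}=-V_{ji}$ with $\int_0^T\!\int_\Sigma\varphi(H^2+V^2)<\infty$ such that the following holds.
\begin{enumerate}
\item For all $Z\in C_c^\infty(X\times(0,T);\R^d)$, with $\Div_\Sigma Z:=\Div Z-\nu\cdot\nabla Z\nu$,
\[
\int_0^T\!\int_\Sigma\sigma\Div_\Sigma Z=\int_0^T\!\int_\Sigma\sigma H\,\nu\cdot Z .
\]
\item For all $p\in C_c^\infty(X\times[0,T);\R^N)$,
\[
\int p(\cdot,0)\cdot\chi^0\,dx+\int_0^T\!\int\partial_tp\cdot\chi\,dx=\int_0^T\!\int_\Sigma p_{ij}V_{ij}.
\]
\item For a.e.\ $t\in(0,T)$,
\begin{equation}\label{DG}
\int_{\Sigma(t)}\varphi\sigma+\frac12\int_0^t\!\int_\Sigma\varphi\Big(\frac{V^2}\mu+\mu\sigma^2H^2\Big)\le\int_{\Sigma^0}\varphi\sigma+\int_0^t\!\int_\Sigma\sigma V\,\nabla\varphi\cdot\nu .
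\end{equation}
\end{enumerate}
\end{definition}

On the torus, \eqref{DG} is \eqref{introDG}, and this is the notion of \cite{LL} imposed at almost every time. The weight on $\R^d$ only serves to admit unbounded interfaces. Regular flows satisfy \eqref{DG} with equality.

\begin{remark}
If $Y$ is minimizing, it becomes strictly minimizing when any positive constant is added to all foreign surface tensions. Thus each line in this direction contains at most one $\sigma$ for which $Y$ is minimizing but not strictly so, and such $\sigma$ form a Lebesgue null set. For all other $\sigma$ we obtain an equivalence: \emph{weak-strong uniqueness holds for all mobilities and all regular flows with junctions of prescribed types if and only if these junctions are minimizing.}
\end{remark}

\begin{corollary}\label{cor}
Let $X=\R^d/\mathbf Z^d$ and let $\bar\chi$ be as in Theorem~\ref{thm:main}. Let $\chi^h$ be the thresholding scheme of \cite{SE} started from $\bar\chi(0)$, under the standing assumptions of \cite{LL}. If $\chi^h\rightharpoonup\chi$ along a sequence $h\downarrow0$ and the time-integrated thresholding energies converge to the time-integrated energy of $\chi$, then $\chi=\bar\chi$.
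\end{corollary}

Indeed, by \cite[Theorem 1]{LL} the limit satisfies (1) and (2) of Definition~\ref{def:DG}. It also satisfies (3) at the final time $T$, with the first term replaced by the upper limit of its averages over $(T-\tau,T)$ as $\tau\downarrow0$. By the lower semicontinuity in \cite[Lemma 4]{LL}, the energy convergence is inherited by every interval $(0,t)$. Hence \eqref{DG} holds at all Lebesgue points of the energy, and Theorem~\ref{thm:main} applies.

\medskip

Theorem~\ref{thm:main} rests on two statements about planar partitions $\chi$. Put $q_l:=0$ for foreign $l$, and define
\begin{gather*}
S(A):=\int_{\Sigma\cap A}(\sigma_{ij}-q_{ij}\cdot\nu_{ij}),\qquad v_r:=\int_{B_r}\dist(z,\Gamma)\,|\chi-Y|\,dz,\\
\beta(A):=\sum_{ij\text{ native}}\int_{\Sigma_{ij}\cap A}|\nu_{ij}-n_{ij}|^2\,d\Hh^1+\Hh^1(\Sigma^f\cap A).
\end{gather*}
The integrand of $S$ equals $\frac{\sigma_{ij}}2|\nu_{ij}-n_{ij}|^2$ on native interfaces, and it may be negative on foreign ones. In any case $|S|\le C\beta$. Since the $s$-neighborhood of $\Gamma$ in $B_r$ has area at most $Crs$, we have
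\begin{equation}\label{L1v}
\|\chi-Y\|_{L^1(B_r)}^2\le Cr\,v_r .
\end{equation}
The first statement is the planar G\aa rding inequality.

\begin{proposition}\label{prop:garding}
If $Y$ is strictly minimizing, there are $c,C>0$ such that for all $r>0$ and all partitions of $B_{2r}$
\[
c\,\Hh^1(\Sigma^f\cap B_r)\le S(B_r)+C\beta(B_{2r}\setminus B_r)+Cr^{-2}v_{2r}.
\]
\end{proposition}

The second statement provides the correction for the mobilities. We call $h:\R^2\setminus\{0\}\to\R^N$ a \emph{pressure} if it is smooth and $0$-homogeneous, and if for each native pair $h_{ij}$ equals a constant $c_{ij}$ on $\Co_{ij}$. The sum $c_{12}+c_{23}+c_{31}$ need not vanish.

\begin{proposition}\label{prop:Q}
There are $K,C$ with the following property. For every $r_0>0$, $n\in\mathbf N$, and every pressure $h$, there is a functional $Q=Q[h]$ on $L^1(B_{2Kr_0};\R^N)$ which depends linearly on $h$. It is differentiable, and $DQ(u)$ is a continuous function supported in $\overline B_{r_0}$. On the set of maps $u$ with values in the probability simplex, $u\mapsto DQ(u)$ is Lipschitz from $L^1$ to $C^0$.

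If $\|h\|_{C^2(\partial B_1)}\le1$, then $|DQ(u)|\le C$ for all such $u$. Moreover, every partition $\chi$ satisfies, with $\beta=\beta(B_{2Kr_0})$ and $v=v_{2Kr_0}$,
\begin{gather}
|Q(\chi)|\le C\big(r_0\beta+r_0^{-1}v\big),\label{Qsmall}\\
\sum_{ij\text{ native}}\int_{\Sigma_{ij}\cap B_{r_0}}\big|(h+DQ(\chi))_{ij}-c_{ij}\big|^2d\Hh^1\le C\big(\beta+r_0^{-2}v+2^{-n}r_0\big).\label{Qmatch}
\end{gather}
\end{proposition}

Without the term $DQ$, the left-hand side of \eqref{Qmatch} is in general of order $|a|$ for $\chi=Y^a$, whereas $\beta=0$ and $v\sim r_0|a|^2$.

\section{Construction of suitable coordinates and vector fields}\label{sec:construction}

Let $\bar\chi$ be a regular flow. Near each component of $J(t)$ we call its three phases $1,2,3$ and use the notation of Section~\ref{sec:setup}.

\subsection{Coordinates}

Extend $\bar\Sigma_{ij}(0)$ smoothly a little beyond its boundary, move the extension by $\Phi_t$, and let $s_{ij}$ be the signed distance to the result. We may assume $\bar\nu_{ij}=\nabla s_{ij}$ near $\bar\Sigma_{ij}$.

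By \eqref{herring}, the function $\sigma_{12}s_{12}+\sigma_{23}s_{23}+\sigma_{31}s_{31}$ vanishes to second order on $J(t)$. Near $J(t)$ it is therefore of the form $\alpha s_{12}+\alpha's_{23}$, with smooth $\alpha,\alpha'$ that vanish on $J(t)$. Hence the equations
\[
z\cdot n_{12}=\Big(1-\frac{\alpha}{\sigma_{12}}\Big)s_{12},\qquad z\cdot n_{23}=\Big(1-\frac{\alpha'}{\sigma_{23}}\Big)s_{23},\qquad z\cdot n_{31}=s_{31}
\]
are compatible and define $z(x,t)\in\R^2$. Let $y(x,t)\in J:=J(0)$ be the image under $\Phi_t^{-1}$ of the nearest point of $J(t)$. For some $\rho_0>0$, the pair $(z,y)$ is a smooth system of coordinates on the tube $\Tu_{\rho_0}$, where $\Tu_r:=\{|z|<r\}$. Its inverse $x=\Theta(z,y,t)$ satisfies
\[
\bar\chi(\Theta(z,y,t),t)=Y(z).
\]
The map $L:=D_z\Theta(0,y,t)$ is an isometry onto the normal plane of $J(t)$, and $Ln_{ij}=\bar\nu_{ij}$ there.

We glue $\partial_t\Theta$ to the vector field of Definition~\ref{def:regular} by a cut-off and decrease $\rho_0$. This gives a smooth field $U$ whose flow carries $\bar\chi(0)$ to $\bar\chi(t)$, and for which $D_t:=\partial_t+U\cdot\nabla$ annihilates $z$ and $y$ in $\Tu_{\rho_0}$.

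For a partition $\chi$ define the slices $\chi_y:=\chi(\Theta(\cdot,y,t))$. Let $dy$ be the measure $\Hh^{d-2}$ on $J$, and let $\operatorname{Jac}$ be the Jacobian of $\Theta$ with respect to $dz\,dy$. Put
\[
\varpi(y,t):=(\varphi\operatorname{Jac})|_{z=0},\qquad w:=\frac{\varpi}{\varphi\operatorname{Jac}}=1+O(|z|),\qquad\nu':=(D_z\Theta)^T\nu\in\R^2 .
\]
Note that $|\partial_t\varpi|\le C\varpi$ and $\sup_t\int_J\varpi\,dy<\infty$. Slicing gives
\begin{equation}\label{slice}
\int_J\varpi\int_{\Sigma(\chi_y)}g(z,y,\nu)\,dy=\int_{\Sigma\cap\Tu_{\rho_0}}\varphi\,w\,|\nu'|\,g\Big(z,y,\frac{\nu'}{|\nu'|}\Big).
\end{equation}

\subsection{Vector fields}

Let $\omega_{12},\omega_{23},\omega_{31}$ be a smooth $0$-homogeneous partition of unity on $\R^2\setminus\{0\}$ with $\omega_{ij}=1$ on $\Co_{ij}$. Let $O_{ij}(x,t)$ be the smallest rotation that takes $Ln_{ij}$ to $\bar\nu_{ij}(x,t)$. It is smooth in the tube and equals the identity on $J(t)$. After decreasing $\rho_0$ once more, we define in the tube
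\[
A:=\sum\omega_{ij}(z)\,O_{ij}L,\qquad\hat L:=A(A^TA)^{-1/2},\qquad\xi^\rig_l:=\hat Lq_l .
\]
Then $\hat L$ is an isometry from $\R^2$ into $\R^d$, and $\hat Ln_{ij}=\bar\nu_{ij}$ for $z\in\Co_{ij}$. Since $O_{ij}-I=O(|z|)$, both $\hat L$ and $D_t\hat L$ are Lipschitz. Rotating the Herring triangle in this way is an idea from \cite{FHLS}.

Next choose smooth cut-offs $0\le\eta_{ij}\le1$ on the complement of the junctions, with $D_t\eta_{ij}=0$ and with disjoint supports, on which $\bar\nu_{ij}=\nabla s_{ij}$ and $c\,\delta_{ij}\le|s_{ij}|\le\frac12$. In $\Tu_{\rho_0}$ we take $\eta_{ij}$ to be $0$-homogeneous in $z$ and equal to one on $\Co_{ij}$. Outside we take it equal to one near $\bar\Sigma_{ij}$. Set
\[
\xi^\ext_l:=\sum_{i<j}\eta_{ij}\,(1-s_{ij}^2)\,\frac{\sigma_{il}-\sigma_{jl}}2\,\bar\nu_{ij}.
\]
On the support of $\eta_{ij}$ we have $\xi^\ext_{ij}=\eta_{ij}(1-s_{ij}^2)\sigma_{ij}\bar\nu_{ij}$. For all other pairs, $|\xi^\ext_{lm}|\le\sigma_{lm}-c$ there by the strict triangle inequality. Therefore
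\begin{equation}\label{extcoer}
\sigma_{ij}-\xi^\ext_{ij}\cdot\nu_{ij}\ge c\,e_{ij}.
\end{equation}

Finally, let $0<\rho\le\rho_0/2$, $\ell\in\mathbf N$, and $\rho_k:=2^{-k}\rho$ for $1\le k\le\ell$. Let $0\le\zeta_k\le1$ be a smooth function of $z$ which equals one on $\Tu_{\rho_k}$ and vanishes outside $\Tu_{2\rho_k}$. We define
\[
\bar\zeta:=\frac1\ell\sum_{k=1}^\ell\zeta_k,\qquad\xi:=\bar\zeta\,\xi^\rig+(1-\bar\zeta)\,\xi^\ext,\qquad F:=\int_\Sigma\varphi\,(\sigma-\xi_{ij}\cdot\nu).
\]
We do not claim $|\xi_{ij}|\le\sigma_{ij}$ for foreign pairs.

\begin{lemma}\label{lem:xi}
With constants that depend on $\rho$ and $\ell$, the following holds.
\begin{enumerate}
\item For all pairs,
\begin{gather*}
|\xi_{ij}-\sigma_{ij}\bar\nu_{ij}|+\big|D_t\xi_{ij}+\nabla U^T\xi_{ij}-(\bar\nu_{ij}\cdot\nabla U\bar\nu_{ij})\,\xi_{ij}\big|\le C\delta_{ij},\\
\big||\xi_{ij}|^2-\sigma_{ij}^2\big|+\big|D_t|\xi_{ij}|^2\big|\le C\delta_{ij}^2 .
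\end{gather*}
In particular, $|\sigma\nu-\xi_{ij}|^2+|\sigma-\xi_{ij}\cdot\nu|\le Ce$.
\item Let $m_{ij}:=U\cdot\bar\nu_{ij}/\mu_{ij}+\Div\xi_{ij}$. There are pressures $h(\cdot\,;y,t)$, smooth in $(y,t)$ with uniform bounds, such that for every $r_0\le\rho_\ell$
\[
m_{ij}=h_{ij}-c_{ij}+O(\delta_{ij})\quad\text{in }\Tu_{r_0}\text{ if }ij\text{ is native},
\]
and $|m_{ij}|\le C_{r_0}\delta_{ij}$ in all other cases.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{prop:coercive}
For every partition and every $r\le\rho_0$, with $\rho_0$ small enough,
\begin{equation}\label{slicebound}
\int_J\varpi\,\beta(\chi_y;B_r)\,dy\le C\Ex,\qquad\int_J\varpi\,v_r(\chi_y)\,dy\le C\Vo .
\end{equation}
If the junctions of $\bar\chi$ are strictly minimizing, then $\rho$ and $\ell$ can be chosen so that
\begin{equation}\label{coercive}
F\ge c\,\Ex-C\Vo
\end{equation}
for all partitions and all $t\in[0,T]$.
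\end{proposition}

\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\rho$ and $\ell$ as in Proposition~\ref{prop:coercive}, and put $W_{ij}:=V_{ij}-U\cdot\nu_{ij}$. By (2) in Definition~\ref{def:DG}, we may assume that $\chi$ is continuous in time with values in $L^1_{loc}$ and that $\chi(0)=\chi^0$. Test functions that decay like $\varphi$ are admissible by a cut-off argument. The same property and \eqref{GG} give, for smooth $p$,
\begin{equation}\label{transport}
\Big[\int p\cdot\chi\,dx\Big]_0^t=\int_0^t\!\int\big(\partial_tp+\Div(pU)\big)\cdot\chi\,dx-\int_0^t\!\int_\Sigma p_{ij}W .
\end{equation}

\smallskip
\textsc{step 1}. \emph{The relative energy.} For a vector field $Z$ let
\[
\dot Z:=D_tZ-(Z\cdot\nabla)U+(\Div U)Z,
\]
so that $\Div\dot Z=\partial_t\Div Z+\Div(U\Div Z)$. Using \eqref{transport} with $p_i=-\Div(\varphi\xi_i)$, together with \eqref{GG}, we find
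\begin{equation}\label{flux}
\Big[\int_\Sigma\varphi\,\xi_{ij}\cdot\nu\Big]_0^t=\int_0^t\!\int_\Sigma W\Div(\varphi\xi_{ij})+\big(\varphi\dot\xi_{ij}+(U\cdot\nabla\varphi)\xi_{ij}\big)\cdot\nu .
\end{equation}
To justify this although $\xi$ is only Lipschitz at $J(t)$, we smooth the $\omega_{ij}$ in $\{|z|<\varrho\}$. The fields $\nabla\xi$ and $D_t\xi$ stay bounded as $\varrho\downarrow0$, and $J(t)$ is $\Hh^{d-1}$-negligible, so dominated convergence applies.

In \eqref{DG} we use $-\frac12\mu\sigma^2H^2\le\sigma H\,U\cdot\nu+\frac1{2\mu}(U\cdot\nu)^2$, and we test the curvature identity with $\varphi U$. Since $(U\cdot\nu)^2-V^2=-W^2-2W\,U\cdot\nu$, we obtain for a.e.\ $t$
\[
\Big[\int_\Sigma\varphi\sigma\Big]_0^t\le\int_0^t\!\int_\Sigma\varphi\Big(-\frac{W^2}{2\mu}-\frac{W\,U\cdot\nu}\mu+\sigma\Div_\Sigma U\Big)+\sigma\nabla\varphi\cdot(W\nu+U).
\]
Subtracting \eqref{flux} gives
\[
[F]_0^t\le\int_0^t\!\int_\Sigma\varphi\Big(-\frac{W^2}{2\mu}-W\Big(\frac{U\cdot\nu}\mu+\Div\xi_{ij}\Big)+R_1+R_2\Big),
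\]
where
\[
R_1=\frac{\nabla\varphi}\varphi\cdot\big(W(\sigma\nu-\xi_{ij})+U(\sigma-\xi_{ij}\cdot\nu)\big),\qquad R_2=\sigma\Div_\Sigma U-\dot\xi_{ij}\cdot\nu .
\]
Lemma~\ref{lem:xi} gives $|R_1|\le C|W|\sqrt e+Ce$. With $\tilde\nu:=\xi_{ij}/\sigma$, a direct computation as in \cite{FHLS} shows
\begin{align*}
R_2/\sigma={}&(\Div U)(1-\tilde\nu\cdot\nu)-(\nu-\tilde\nu)\cdot\nabla U(\nu-\tilde\nu)\\
&-(\nu-\tilde\nu)\cdot(D_t\tilde\nu+\nabla U^T\tilde\nu)-\tfrac12D_t|\tilde\nu|^2 .
\end{align*}
By Lemma~\ref{lem:xi} each of the four terms is $O(e)$. For the third one we use that $(\nu-\tilde\nu)\cdot\tilde\nu=O(e)$. Therefore
\begin{equation}\label{Fineq}
[F]_0^t\le\int_0^t\!\int_\Sigma\varphi\Big(-\frac{W^2}{2\mu}-Wm+C|W|\sqrt e+Ce\Big).
\end{equation}

\smallskip
\textsc{step 2}. \emph{The correction.} Let $r_0\le\min\{\rho_\ell,\rho_0/(2K)\}$ and $n\in\mathbf N$. With $h$ from Lemma~\ref{lem:xi} and $Q$ from Proposition~\ref{prop:Q}, define
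\[
\mathcal Q(t):=\int_J\varpi\,Q[h(\cdot\,;y,t)](\chi_y(t))\,dy .
\]
By \eqref{Qsmall} and \eqref{slicebound}, $|\mathcal Q|\le Cr_0\Ex+Cr_0^{-1}\Vo$. We fix $r_0$ so small that, with $c$ from \eqref{coercive},
\begin{equation}\label{Qbound}
|\mathcal Q|\le\tfrac c2\,\Ex+C\Vo .
\end{equation}
No constant in this proof depends on $n$. We claim that
\begin{equation}\label{Qchain}
[\mathcal Q]_0^t\le-\int_0^t\!\int_\Sigma\varphi\,w\,p^*_{ij}W+C\int_0^t(\Ex+\Vo),
\end{equation}
where $|p^*|\le C$, $p^*=0$ outside $\Tu_{r_0}$, and $p^*=DQ(\chi_y)$ almost everywhere on the part of $\Sigma$ where $\nu'\ne0$.

Let $\tilde\chi:=\chi\circ\Theta$, extended constantly in time outside $[0,T]$. Since $D_tz=0$ and $D_ty=0$, identity \eqref{transport} says that $\partial_t\tilde\chi$ is a measure with
\[
\int\varpi\,p\cdot d(\partial_t\tilde\chi)=-\int\!\!\int_\Sigma\varphi\,w\,p_{ij}W .
\]
Let $u^\varrho$ be the convolution of $\tilde\chi$ with an even mollifier in time. It takes values in the simplex, and the classical chain rule applies to $\int_J\varpi\,Q[h](u^\varrho)\,dy$.

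The terms in which the derivative falls on $\varpi$ or on $h$ converge to the time integral of $\int_J(\partial_t\varpi\,Q[h]+\varpi\,Q[\partial_th])(\chi_y)\,dy$. As $\partial_th$ is again a pressure, \eqref{Qsmall} and \eqref{slicebound} bound this by the last term in \eqref{Qchain}.

The remaining term is the integral, with respect to $\partial_t\tilde\chi$, of the time convolution of $\mathbf 1_{(0,t)}\varpi\,DQ(u^\varrho)$. After division by $\varpi$, these functions are uniformly bounded. We let $p^*$ be a weak-$*$ limit point as $\varrho\downarrow0$. By Lebesgue's differentiation theorem in time and the Lipschitz continuity of $DQ$, they converge to $DQ(\chi_y(t'))$ uniformly in $z$, for a.e.\ $(y,t')\in J\times(0,t)$. By \eqref{slice}, the exceptional set of $(y,t')$ is negligible for $\Hh^{d-1}dt'$ on $\Sigma\cap\{\nu'\ne0\}$. This proves \eqref{Qchain}.

\smallskip
\textsc{step 3}. \emph{The cancellation.} We claim that for a.e.\ time
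\begin{equation}\label{cancel}
\int_\Sigma\varphi\,|m_{ij}+w\,p^*_{ij}|^2\le C(\Ex+\Vo+2^{-n}).
\end{equation}
Outside $\Tu_{r_0}$, and for foreign pairs inside, the integrand is at most $C\varphi\delta_{ij}^2$. For a native pair in $\Tu_{r_0}$, Lemma~\ref{lem:xi} gives
\[
m_{ij}+w\,p^*_{ij}=w\big((h+p^*)_{ij}-c_{ij}\big)+(1-w)(h_{ij}-c_{ij})+O(\delta_{ij}).
\]
The middle term vanishes on $\Co_{ij}$ and is $O(|z|)=O(\delta_{ij})$ elsewhere. The first term is bounded, and $e\ge c$ where $|\nu'|<\frac12$. Where $|\nu'|\ge\frac12$ we have $p^*=DQ(\chi_y)$, and we apply \eqref{slice}, \eqref{Qmatch}, and \eqref{slicebound}. This yields \eqref{cancel}.

\smallskip
\textsc{conclusion}. Let $\vartheta_i$ solve $D_t\vartheta_i=0$ with $\vartheta_i(\cdot,0)=\min\{\dist(\cdot,\bar\Omega_i(0)),1\}$. Then $\Vo':=\int\varphi\,\vartheta\cdot\chi\,dx$ is comparable to $\Vo$, and $|\vartheta_{ij}|\le C\delta_{ij}$. We apply \eqref{transport} with $p=\varphi\vartheta$, which is admissible as one sees by mollifying the initial values of $\vartheta$. This gives
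\begin{equation}\label{Vineq}
[\Vo']_0^t\le C\int_0^t\Vo+C\int_0^t\!\int_\Sigma\varphi\,|W|\sqrt e .
\end{equation}
By \eqref{coercive}, \eqref{Qbound}, and Lemma~\ref{lem:xi}, the quantity $\mathcal F:=F+\mathcal Q+\Lambda\Vo'$ is comparable to $\Ex+\Vo$ if the constant $\Lambda$ is large. We add \eqref{Fineq}, \eqref{Qchain}, and $\Lambda$ times \eqref{Vineq}. Young's inequality and \eqref{cancel} then give, for a.e.\ $t$,
\begin{align*}
[\mathcal F]_0^t&\le\int_0^t\!\int_\Sigma\varphi\Big(-\frac{W^2}{2\mu}+|W|\big(|m_{ij}+w\,p^*_{ij}|+C\sqrt e\big)\Big)+C\int_0^t(\Ex+\Vo)\\
&\le C\int_0^t(\Ex+\Vo)+C2^{-n}.
\end{align*}
We replace $\mathcal F$ by $\Ex+\Vo$, let $n\to\infty$, and apply Gronwall's lemma to obtain \eqref{stability}. If $\chi^0=\bar\chi(0)$, the right-hand side vanishes, and $\Vo(t)=0$ means $\chi(t)=\bar\chi(t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coercive}]
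In this proof, constants without subscripts do not depend on $\rho$ and $\ell$. We write $\Ex(A):=\int_{\Sigma\cap A}\varphi\,e$, and in the tube we put
\[
S^\rig:=\sigma-\xi^\rig_{ij}\cdot\nu,\qquad S':=\sigma|\nu'|-q_{ij}\cdot\nu' .
\]
For a native pair, $\hat n:=\hat Ln_{ij}$ is a Lipschitz unit field that equals $\bar\nu_{ij}$ on $\bar\Sigma_{ij}$. Thus $S^\rig=\frac\sigma2|\nu-\hat n|^2$, and $e$ is comparable to $S^\rig+\delta_{ij}^2$. For a foreign pair, $e\ge c$ and $|S^\rig|\le C$.

\smallskip
\textsc{step 1}. \emph{Comparison with the slices.} We have $D_z\Theta=\hat L+O(|z|)$. For a foreign pair in $\Tu_\rho$ this gives
\begin{equation}\label{compF}
wS'+\sigma(1-|\nu'|)\le S^\rig+C\rho .
\end{equation}
For a native pair in $\Tu_\rho$ we claim that, with $\kappa:=\rho^{1/3}$,
\begin{equation}\label{compN}
wS'\le S^\rig+C\kappa\,e+C\kappa^{-1}\delta_{ij}^2 .
\end{equation}
The vector $D_z\Theta\,\tau_{ij}$ is tangent to $\bar\Sigma_{ij}$ along $\bar\Sigma_{ij}$, so that $\hat n\cdot D_z\Theta\,\tau_{ij}=O(\delta_{ij})$. Hence
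\[
|\tau_{ij}\cdot\nu'|\le(1+C\rho)|\nu-\hat n|+C\delta_{ij},\qquad n_{ij}\cdot\nu'=\hat n\cdot\nu+O(\rho).
\]
If $|\nu-\hat n|\le\kappa$, then
\[
|\nu'|-n_{ij}\cdot\nu'=\frac{(\tau_{ij}\cdot\nu')^2}{|\nu'|+n_{ij}\cdot\nu'}\le\frac{1+C\kappa}2|\nu-\hat n|^2+C\kappa^{-1}\delta_{ij}^2 .
\]
If $|\nu-\hat n|>\kappa$, the left-hand side is at most $1-\hat n\cdot\nu+C\rho\le(\frac12+C\kappa)|\nu-\hat n|^2$. This proves \eqref{compN}.

The same two cases with a fixed small $\kappa$ give $S'\le Ce$ in $\Tu_{\rho_0}$. By \eqref{slice}, it follows that
\begin{equation}\label{betaloc}
\int_J\varpi\,\beta(\chi_y;A)\,dy\le C\Ex(\{z\in A\})\quad\text{for Borel sets }A\subset B_{\rho_0}.
\end{equation}
This gives the first inequality in \eqref{slicebound}. The second one follows from the definition of $\Vo$.

\smallskip
\textsc{step 2}. \emph{The distance term is of lower order.} For native pairs we claim
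\begin{equation}\label{distlow}
\int_{\Sigma_{ij}\cap\Tu_\rho}\varphi\,\delta_{ij}^2\,d\Hh^{d-1}\le C\rho^2\Ex+C\Vo .
\end{equation}
Let $k_i$ be a unit vector in the open sector $Y_i$, so that $k_i\cdot n_{ij}<0$ for both native $j\ne i$. If $\rho$ is small, then $-\nu_{ij}\cdot D_z\Theta\,k_i\ge c-Ce_{ij}$ in $\Tu_{2\rho}$ for every $j\neq i$. Let $\zeta$ be a cut-off for $\Tu_\rho$ in $\Tu_{2\rho}$ with $|\nabla\zeta|\le C/\rho$, and put $Z:=\varphi\,\zeta\dist^2(z,Y_i)\,D_z\Theta\,k_i$. Then $|\Div Z|\le C\varphi\dist(z,Y_i)$, and so
\[
c\int\varphi\,\zeta\dist^2(z,Y_i)\,d|\nabla\chi_i|\le-\int\chi_i\Div Z\,dx+C\rho^2\Ex\le C\Vo+C\rho^2\Ex .
\]
Since $\delta_{ij}\le C\dist(z,Y_i)+C\dist(z,Y_j)$, this implies \eqref{distlow}.

\smallskip
\textsc{step 3}. \emph{Coercivity near the junction.} Let $\mathcal A_k:=\Tu_{2\rho_k}\setminus\Tu_{\rho_k}$, and put
\[
I_k:=\int_{\Sigma\cap\Tu_{\rho_k}}\varphi\,S^\rig,\qquad R_k:=C\Ex(\mathcal A_k)+C\kappa\Ex+C_{\rho,k}\Vo,
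\]
where the constants in $R_k$ may grow from line to line. We apply Proposition~\ref{prop:garding} with $r=\rho_k$ to each slice and integrate against $\varpi\,dy$. By \eqref{slice}, \eqref{slicebound}, and \eqref{betaloc},
\[
c\int_{\Sigma^f\cap\Tu_{\rho_k}}\varphi\,|\nu'|\le\int_{\Sigma\cap\Tu_{\rho_k}}\varphi\,wS'+R_k .
\]
Inserting \eqref{compF}, \eqref{compN}, and \eqref{distlow} gives
\[
\int_{\Sigma^f\cap\Tu_{\rho_k}}\varphi\,\big(c|\nu'|+\sigma(1-|\nu'|)\big)\le I_k+R_k .
\]
As $|\nu'|\le1+C\rho$, the weighted area of $\Sigma^f\cap\Tu_{\rho_k}$ is at most $C(I_k+R_k)$. The native part of $I_k$ is at most $I_k$ plus a multiple of this area. Together with \eqref{distlow}, this shows
\[
I_k\ge c\,\Ex(\Tu_{\rho_k})-R_k .
\]

\smallskip
\textsc{conclusion}. The functional $F$ is the average of the functionals $F_k$ obtained by replacing $\bar\zeta$ with $\zeta_k$. The integrand of $F_k$ equals $\varphi S^\rig$ in $\Tu_{\rho_k}$. By \eqref{extcoer}, it is at least $c\varphi e$ outside $\Tu_{2\rho_k}$ and at least $-C\varphi e$ on $\mathcal A_k$. Hence $F_k\ge c\,\Ex-R_k$. The sets $\mathcal A_k$ are disjoint, and therefore
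\[
F\ge\big(c-C/\ell-C\rho^{1/3}\big)\Ex-C_{\rho,\ell}\Vo .
\]
It remains to choose $\ell$ large and $\rho$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:garding}]
By scaling we may assume $r=1$. Put $A:=B_2\setminus B_1$, and let $\eta>0$ be small.

Suppose first that $\beta(A)+\|\chi-Y\|_{L^1(A)}>\eta$. For a cut-off $\psi$ of $B_1$ in $B_2$, identity \eqref{GG} with $Z_l=\psi q_l$ gives
\[
c\,\Hh^1(\Sigma\cap B_1)\le\int_\Sigma\psi\sigma\le S(B_1)+C\beta(A)+C .
\]
By assumption and \eqref{L1v}, the last constant is at most $C\beta(A)+Cv_2$.

Otherwise, Lemma~\ref{lem:circle} in the Appendix provides $s\in(1,2)$ such that the trace of $\chi$ on $\partial B_s$ has exactly three jumps, close to those of $Y$. We claim that some rigid motion $Y'$ of $Y$ has the same trace. An infinitesimal translation $a$ and rotation $\theta$ move the three jumps by $a\cdot n_{ij}+\theta s$, for $ij=12,23,31$ and a suitable orientation. This linear map is invertible: if all three numbers vanish, then adding them with weights $\sigma_{ij}$ gives $\theta=0$, and thus $a=0$. So the claim follows from the inverse function theorem.

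We extend $\chi|_{B_s}$ by $Y'$ and apply \eqref{strictmin}, which is invariant under rigid motions. Since $Y'$ has only native interfaces, and since the traces agree,
\[
E(\chi;B_s)-\varepsilon\Hh^1(\Sigma^f\cap B_s)\ge E(Y';B_s)\ge\int_{\Sigma(Y')\cap B_s}q_{ij}\cdot\nu=\int_{\Sigma\cap B_s}q_{ij}\cdot\nu .
\]
Thus $\varepsilon\Hh^1(\Sigma^f\cap B_1)\le S(B_s)\le S(B_1)+C\beta(A)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Q}]
Let $K$ be the constant from Lemma~\ref{lem:rigid} in the Appendix. Throughout, $u$ takes values in the simplex and $\|h\|_{C^2(\partial B_1)}\le1$.

\smallskip
\textsc{step 1}. \emph{Locating the junction.} There is a smooth function $\psi$ with values in $\R^{2\times N}$, supported in $\{\frac12<|z|<1\}$, such that
\[
\Psi(u):=\int\psi\,(u-Y)\,dz\quad\text{satisfies}\quad\Psi(Y^a)=a\ \text{ for small }|a|.
\]
Indeed, for $j=2,3$, integrate the first component of $Y^a-Y$ against $\alpha(z\cdot\tau_{1j})\,\alpha'(z\cdot n_{1j})$. Here $\alpha$ has integral one and is supported near $\frac34$, and $\alpha'$ has small support and equals one near $0$. The result is $a\cdot n_{1j}$, and these two numbers determine $a$ linearly.

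Let $\lambda\in(0,\frac15]$ and $r_k:=\lambda^kr_0$. Let $\Pi:\R^2\to\R^2$ be smooth with $|D\Pi|\le1$, $|\Pi|\le\lambda/10$, and $\Pi(a)=a$ for $|a|\le\lambda/20$. Define $a_0:=0$ and
\begin{equation}\label{recursion}
a_{k+1}:=a_k+r_k\,\Pi\big(\Psi(u(a_k+r_k\,\cdot))\big).
\end{equation}
The derivative of the right-hand side with respect to $a_k$ is bounded by a constant $M\ge1$ that depends on $\psi$ but not on $\lambda$. We fix $\lambda$ so that $\lambda M^2\le\frac14$ and $(K+1)\lambda\le1$. From now on, constants may depend on $\lambda$. Put
\[
\varepsilon_k:=r_k^{-2}\|u-Y^{a_k}\|_{L^1(B_{Kr_k}(a_k))}\le C .
\]
Then
\begin{equation}\label{steps}
|a_{k+1}-a_k|\le Cr_k\varepsilon_k,\qquad|a_j-a_k|\le r_{k+1}/8\quad\text{for }j>k .
\end{equation}
In particular, the discs $B_{r_k}(a_k)$ are nested, and $a_k$ converges to a point $a_\infty$.

\smallskip
\textsc{step 2}. \emph{A square function estimate.} If $u=\chi$ is a partition, we claim that
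\begin{equation}\label{square}
\Lambda:=\sum_{k\ge0}r_k\varepsilon_k^2\le C\big(\beta+r_0^{-2}v\big).
\end{equation}
Let $\beta_1$ be defined like $\beta$, but with $|\nu_{ij}-n_{ij}|$ in place of its square. Put $t_k:=\min\{\beta_1(B_{Kr_k}(a_k))/r_k,\,1\}$.

Suppose that $\varepsilon_k+t_k\le\eta$ for a small $\eta$. Lemma~\ref{lem:rigid} gives a point $a$, with $|a-a_k|/r_k$ as small as we like, such that $\|\chi-Y^a\|_{L^1(B_{r_k}(a_k))}\le Cr_k^2t_k$. The argument of $\Pi$ in \eqref{recursion} is then $(a-a_k)/r_k+O(t_k)$, and it lies in the region where $\Pi$ is the identity. Hence $|a_{k+1}-a|\le Cr_kt_k$. Since $B_{Kr_{k+1}}(a_{k+1})\subset B_{r_k}(a_k)$, we conclude that $\varepsilon_{k+1}\le Ct_k$.

If $k_*$ is the first index with $\varepsilon_{k_*}+t_{k_*}>\eta$, then
\[
\sum_{k\ge k_*}r_k\varepsilon_k^2\le Cr_{k_*}\le Cr_{k_*}(\varepsilon_{k_*}^2+t_{k_*}^2).
\]
Whether or not such an index exists, we obtain $\Lambda\le Cr_0\varepsilon_0^2+C\sum_kr_kt_k^2$. By \eqref{L1v}, $r_0\varepsilon_0^2\le Cr_0^{-2}v$.

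For the sum, let $B^k:=B_{(K+1)r_k}(a_\infty)\supset B_{Kr_k}(a_k)$ and $b_j:=\beta(B^j\setminus B^{j+1})$. By the Cauchy-Schwarz inequality and Lemma~\ref{lem:length}(1),
\[
\beta_1(B^j\setminus B^{j+1})\le C\sqrt{r_jb_j}+Cb_j .
\]
Using also $t_k\le1$, we get
\[
r_kt_k^2\le C\Big(\sum_{j\ge k}\lambda^{(j-k)/2}\sqrt{b_j}\Big)^2+C\min\{r_k,\beta^2/r_k\}.
\]
Summed over $k$, the first term is at most $C\sum_jb_j\le C\beta$ by Young's convolution inequality. The second term gives two geometric series, each bounded by $C\beta$. This proves \eqref{square}.

\smallskip
\textsc{step 3}. \emph{Definition of $Q$ and proof of \eqref{Qsmall}.} Let $\zeta$ be a smooth cut-off for $B_{1/2}$ in $B_1$ which on each cone $\Co_{ij}$ depends only on $z\cdot\tau_{ij}$. Put
\[
g(z):=\big(\zeta(z)-\zeta(z/\lambda)\big)h(z),\qquad\gamma:=-\int\nabla g\cdot Y\,dz\in\R^2 .
\]
We define
\[
Q_k(a,u):=\int\Big(g\Big(\frac{z-a}{r_k}\Big)-g\Big(\frac z{r_k}\Big)\Big)\cdot u\,dz-r_k\,\gamma\cdot a,\qquad Q(u):=\sum_{k=0}^nQ_k(a_k,u).
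\]
The points $a_k$ do not depend on $h$, so $Q$ is linear in $h$. It is a smooth function of finitely many integrals of $u$ against smooth kernels, centered at points that depend smoothly on $u$. This gives the stated regularity.

The function $a\mapsto\int g\cdot Y^a$ is affine near $a=0$. Indeed, its gradient is $-\sum n_{ij}\int_{\Gamma_{ij}+a}g_{ij}\,d\Hh^1$, and $g_{ij}$ depends only on $z\cdot\tau_{ij}$ in $\Co_{ij}$. The gradient at $0$ is $-\gamma$. It follows that $Q_k(a,Y^a)=0$ for $|a|\le cr_k$.

If $|a_k|\le cr_k$, we may therefore subtract $Q_k(a_k,Y^{a_k})$ and get $|Q_k(a_k,u)|\le C|a_k|r_k\varepsilon_k$. If $|a_k|>cr_k$, then trivially $|Q_k(a_k,u)|\le C|a_k|r_k$. By \eqref{steps}, $\bar a:=\sup_k|a_k|\le C\sum_kr_k\varepsilon_k$. Hence
\[
|Q(u)|\le C\bar a\sum_kr_k\varepsilon_k+C\bar a^2\le C\Big(\sum_kr_k\varepsilon_k\Big)^2\le Cr_0\Lambda ,
\]
and \eqref{Qsmall} follows from \eqref{square}.

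\smallskip
\textsc{step 4}. \emph{The derivative.} By the choice of $\gamma$,
\[
\nabla_aQ_k(a_k,u)=-\frac1{r_k}\int\nabla g\Big(\frac{z-a_k}{r_k}\Big)\cdot(u-Y^{a_k})\,dz=O(r_k\varepsilon_k).
\]
By \eqref{recursion}, the derivative of $a_k$ with respect to $u$ is a sum over $j<k$ of the functions $r_j^{-1}\psi((z-a_j)/r_j)$, multiplied by matrices of norm at most $M^{k-j}$. Therefore
\[
DQ(u)=\sum_{k=0}^n\Big(g\Big(\frac{z-a_k}{r_k}\Big)-g\Big(\frac z{r_k}\Big)\Big)+\sum_{j<n}\psi\Big(\frac{z-a_j}{r_j}\Big)^T\pi_j,
\]
with vectors $\pi_j\in\R^2$ that satisfy $|\pi_j|\le C\sum_{k>j}(\lambda M)^{k-j}\varepsilon_k$. Since $\sqrt\lambda\,M\le\frac12$, we have
\[
|\pi_j|\le C,\qquad\sum_jr_j|\pi_j|^2\le C\Lambda .
\]
By \eqref{steps}, the supports in each of the sums have bounded overlap and lie in $\overline B_{r_0}$. Thus $|DQ(u)|\le C$.

The sum of the $g(z/r_k)$ telescopes. Outside $B_{r_{n+1}}(0)$ we get
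\[
h+DQ(u)=\big(1-\zeta(z/r_0)\big)h+\sum_{k=0}^ng\Big(\frac{z-a_k}{r_k}\Big)+\sum_{j<n}\psi\Big(\frac{z-a_j}{r_j}\Big)^T\pi_j .
\]
Consider the ring $A_k:=B_{r_k}(a_k)\setminus B_{r_{k+1}}(a_{k+1})$ for $k\le n$. On it, only the terms $k-1$ and $k$ of the first sum and the term $j=k$ of the second sum can be nonzero. For $k=0$, the first summand on the right-hand side plays the role of the term $k-1$, and for $k\ge1$ it vanishes.

Replacing $a_{k-1}$ by $a_k$ costs $O(\varepsilon_{k-1})$. The two terms then add up to $h(z-a_k)\big(1-\zeta((z-a_k)/r_{k+1})\big)$. This last cut-off is $O(\varepsilon_k)$ on $A_k$, because it would vanish there if it were centered at $a_{k+1}$. With $\varepsilon_{-1}=\pi_n=0$, we have shown
\begin{equation}\label{onring}
h+DQ(u)=h(z-a_k)+O\big(\varepsilon_{k-1}+\varepsilon_k+|\pi_k|\big)\quad\text{on }A_k\setminus B_{r_{n+1}}(0).
\end{equation}

\smallskip
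\textsc{step 5}. \emph{Proof of \eqref{Qmatch}.} Let $u=\chi$ be a partition. The integrand in \eqref{Qmatch} is bounded. By Lemma~\ref{lem:length}(1), the discs $B_{r_{n+1}}(0)$ and $B_{r_{n+1}}(a_{n+1})$ therefore contribute at most $C(\beta+r_n)$. By the same lemma, the error terms in \eqref{onring} contribute at most
\[
C\sum_k\big(\varepsilon_{k-1}+\varepsilon_k+|\pi_k|\big)^2\big(r_k+\beta(A_k)\big)\le C(\Lambda+\beta).
\]
Since $h_{ij}(z-a_k)=c_{ij}$ on $a_k+\Co_{ij}$, it remains to bound the length of $\Sigma_{ij}$ in $A_k\setminus(a_k+\Co_{ij})$.

The closures of $Y_i$ and $Y_j$ meet only in $\Gamma_{ij}$. So this set is covered by a bounded number of discs of radius $cr_k$, whose doubles lie in
\[
A_k':=\{r_{k+1}/2<|z-a_k|<2r_k\}
\]
and miss $a_k+Y_i$ or $a_k+Y_j$. In each doubled disc, the corresponding phase has area at most $Cr_k^2\varepsilon_k$. By Lemma~\ref{lem:length}(2), the length in question is at most $C\beta(A_k')+Cr_k\varepsilon_k^2$. The rings $A_k'$ have bounded overlap by \eqref{steps}. Summing over $k$ and using \eqref{square} completes the proof.
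\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Let $E_*(\chi;A):=\int_{\Sigma\cap A}\sigma e^{|z|^2/4}$ and $\sigma_*:=\sigma_{12}+\sigma_{23}+\sigma_{31}$. By the direct method, there is a minimizer $\chi^R$ of $E_*(\cdot\,;\overline B_R)$ among the partitions of $\R^2$ that equal $Y$ outside $\overline B_R$.

\smallskip
\textsc{step 1}. \emph{Confinement.} Write $Y_i=\{u_i>0\}$ with $u_i(z)=z\cdot k_i-|z|\cos\alpha_i$, where $k_i$ is the unit bisector and $\alpha_i<\frac\pi2$ is half the opening angle. Let $\gamma$ be smooth, bounded, and nondecreasing, with $\gamma=0$ on $(-\infty,2]$ and $\gamma>0$ elsewhere. Put $Z:=-\gamma(u_i)\nabla u_i$.

Since $z\cdot Z=-\gamma(u_i)u_i\le0$, the forward flow of $Z$ does not increase $|z|$. It also preserves $\{u_i>2\}\subset Y_i$ and fixes all other points. It therefore produces admissible competitors, and so
\[
0\le\int_\Sigma\sigma e^{|z|^2/4}\Big(\Div_\Sigma Z+\frac{z\cdot Z}2\Big)\le\int_\Sigma\sigma e^{|z|^2/4}\,\gamma(u_i)\Big(\frac1{|z|}-\frac{u_i}2\Big).
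\]
The last factor is negative where $u_i>2$, because $|z|\ge u_i$. Thus the convex unbounded set $\{u_i>2\}$ contains no interface and belongs to phase $i$. Hence $\chi^R=Y$ outside a neighborhood of $\Gamma$ whose width does not depend on $R$.

\smallskip
\textsc{step 2}. \emph{The limit.} By Step 1 there is $r_1$ such that every circle of radius at least $r_1$ meets the three phases in cyclic order. Slicing and the triangle inequality give $\int_\Sigma\sigma k(|z|)\ge\sigma_*\int k(s)\,ds$ for all $k\ge0$ supported in $[r_1,R]$. For $r_1<r<R$ we take $k(s)=(e^{s^2/4}-\mathbf 1_{s<r})\mathbf 1_{[r_1,R]}(s)$, and we subtract the resulting inequality from $E_*(\chi^R;\overline B_R)\le\sigma_*\int_0^Re^{s^2/4}ds$. This yields
\begin{equation}\label{lineargrowth}
E(\chi^R;B_r)\le\sigma_*r+C .
\end{equation}
A subsequence of $\chi^R$ converges in $L^1_{loc}$ to a partition $\chi_*$, which inherits \eqref{lineargrowth} and the conclusion of Step 1. By lower semicontinuity and the usual pasting along circles, $\chi_*$ minimizes $E_*$ under compactly supported perturbations.

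The junction $Y$ does not have this property. Indeed, a competitor with strictly smaller $E$ also has strictly smaller $E_*$ once it is scaled into a small disc around the origin. Hence $\chi_*\ne Y$. Varying $\chi_*$ along $e^{-|z|^2/4}Z$, for arbitrary test fields $Z$, shows that it has the weak mean curvature $H=-z\cdot\nu/2$.

\smallskip
\textsc{step 3}. \emph{The flow.} For $x=(z,y)\in\R^2\times\R^{d-2}$ put $\chi(x,t):=\chi_*(z/\sqrt t)$. By Step 1, $\chi(t)\to Y\times\R^{d-2}$ in $L^1_{loc}$ as $t\downarrow0$. By scaling, $V=z\cdot\nu/(2t)=-H$, which is \eqref{mcf}.

We differentiate the weighted energy by scaling, and we test the curvature identity with $\varphi\,(z,0)/(2t)$. For $t>0$ this gives
\[
\frac d{dt}\int_{\Sigma(t)}\varphi\sigma=\frac1{2t}\int_{\Sigma(t)}\sigma(\varphi+z\cdot\nabla_z\varphi)=\int_{\Sigma(t)}\sigma\big(-\varphi V^2+V\,\nabla\varphi\cdot\nu\big).
\]
By \eqref{lineargrowth}, the planar energy at time $t$ in $B_r$ is at most $\sigma_*r+C\sqrt t$. As $\varphi$ is a decreasing function of $|z|$ for fixed $y$, it follows that $\int_{\Sigma(t)}\varphi\sigma$ is bounded on $(0,T)$ and that $\limsup_{t\downarrow0}\int_{\Sigma(t)}\varphi\sigma\le\int_{\Sigma^0}\varphi\sigma$. By Young's inequality, $\int_0^T\!\int_\Sigma\varphi V^2<\infty$. Integrating the identity above gives \eqref{DG}, because $\frac12(V^2/\mu+\mu\sigma^2H^2)=\sigma V^2$.
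\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:xi}}

Argument for (1). The fields $\xi_{ij}$ and $D_t\xi_{ij}$ are Lipschitz, and $\xi_{ij}=\sigma_{ij}\nabla s_{ij}$ on $\bar\Sigma_{ij}$. The function $D_ts_{ij}$ vanishes on $\bar\Sigma_{ij}$, so its gradient $D_t\nabla s_{ij}+\nabla U^T\nabla s_{ij}$ is normal there. Its normal component is $\bar\nu_{ij}\cdot\nabla U\bar\nu_{ij}$, because $|\nabla s_{ij}|=1$. This proves the first estimate.

For the second estimate we distinguish three regions.
\begin{itemize}
\item On $\{z\in\Co_{ij}\}$, and near $\bar\Sigma_{ij}$ outside the tube, we have
\begin{equation}\label{explicit}
\xi_{ij}=\sigma_{ij}\big(1-(1-\bar\zeta)s_{ij}^2\big)\nabla s_{ij},
\end{equation}
and $|s_{ij}|+|D_ts_{ij}|\le C\delta_{ij}$.
\item In $\Tu_{\rho_\ell}$ we have $|\xi_{ij}|=\sigma_{ij}$ if the pair is native.
\item In all remaining cases $\delta_{ij}\ge c$.
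\end{itemize}
The last assertion of (1) follows from $2\sigma(\sigma-\xi_{ij}\cdot\nu)=|\sigma\nu-\xi_{ij}|^2+\sigma^2-|\xi_{ij}|^2$.

Argument for (2). In $\Tu_{\rho_\ell}$ we have $\xi=\xi^\rig$. The matrix $\hat L$ is a smooth function of $x$, $t$, and the $\omega_{ij}(z)$, and on $J(t)$ it does not depend on the $\omega_{ij}$. Taylor expansion in $z$ gives $\Div\xi_l=h_l(z;y,t)+O(|z|)$, where $h$ is smooth and $0$-homogeneous in $z$ and smooth in $(y,t)$.

On $\Co_{ij}$ we have $\Div\xi_{ij}=\sigma_{ij}\Delta s_{ij}$. Thus $h_{ij}$ equals there the value $c_{ij}(y,t)$ of $\sigma_{ij}H_{ij}$ at $\Theta(0,y,t)$, and $h$ is a pressure.

By \eqref{mcf}, the smooth function $U\cdot\nabla s_{ij}/\mu_{ij}+\sigma_{ij}\Delta s_{ij}$ vanishes on $\bar\Sigma_{ij}$. Hence $m_{ij}=O(\delta_{ij})$ wherever \eqref{explicit} holds. In $\Tu_{r_0}$ outside $\Co_{ij}$, we have $m_{ij}=h_{ij}-c_{ij}+O(|z|)$ and $|z|\le C\delta_{ij}$ for a native pair. In the remaining cases $m_{ij}$ is bounded and $\delta_{ij}\ge c_{r_0}$. \qed

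\subsection{Planar partitions of small excess}

In this subsection $Y$ need not be minimizing.

\begin{lemma}\label{lem:circle}
For every $\theta>0$ there is $\eta>0$ with the following property. If $\beta(A)+\|\chi-Y\|_{L^1(A)}\le\eta$ for $A=B_2\setminus B_1$, then for a set of $s\in(1,2)$ of positive measure the trace of $\chi$ on $\partial B_s$ has exactly three jumps. They are of the same types as those of $Y$ and lie within distance $\theta$ of them.
\end{lemma}

\begin{proof}
Let $j(s)$ be the sum of the surface tensions over the jumps on $\partial B_s$, and let $\sigma_*=\sigma_{12}+\sigma_{23}+\sigma_{31}$. Fix $0\le\psi\in C_c^\infty(1,2)$ with integral one. We apply \eqref{GG} with $Z_l=\psi(|z|)q_l$ to both $\chi$ and $Y$. Together with slicing, this gives
\[
\int\psi(s)\,j(s)\,ds\le\int_\Sigma\psi(|z|)\,\sigma\le\sigma_*+C\eta .
\]
Outside a set of radii of measure $\sqrt\eta$, the traces of $\chi$ and $Y$ are $\sqrt\eta$-close in $L^1$. For these radii the trace of $\chi$ visits the phases $1,2,3$ in cyclic order. By the strict triangle inequality, $j(s)\ge\sigma_*+c$ unless there are exactly three jumps. For small $\eta$ this lower bound cannot hold for almost all of these radii. The position of the jumps follows from the closeness in $L^1$.
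\end{proof}

\begin{lemma}\label{lem:length}
\begin{enumerate}
\item If $D$ is a disc or the difference of two nested discs, then $\Hh^1(\Sigma\cap D)\le C\beta(D)+C\Hh^1(\partial D)$.
\item For every native phase $i$ and concentric discs $B_r\subset B_{2r}$,
\[
|\nabla\chi_i|(B_r)\le C\beta(B_{2r})+Cr^{-3}|\Omega_i\cap B_{2r}|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k_i$ be a unit vector in the open sector $Y_i$. Since $k_i\cdot n_{ij}<0$ for both native $j\ne i$, we have $|\nabla\chi_i|\le Ck_i\cdot\nabla\chi_i+C\beta$ as measures. The Gauss-Green formula gives
\begin{equation}\label{mono}
|\nabla\chi_i|(D)\le C\beta(D)+C\int_{\partial D}\chi_i\,d\Hh^1,
\end{equation}
which implies (1).

For (2), let $r=1$ and $b:=\beta(B_2)+|\Omega_i\cap B_2|$. Averaging \eqref{mono} over the discs of radius between $\frac32$ and $2$ gives $|\nabla\chi_i|(B_{3/2})\le Cb$. If $b$ exceeds a small constant, this implies the claim. Otherwise, slicing provides $s\in(1,\frac32)$ such that $\chi_i$ has no jump on $\partial B_s$ and is not identically one there. So it vanishes on $\partial B_s$, and \eqref{mono} gives $|\nabla\chi_i|(B_s)\le C\beta(B_2)$.
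\end{proof}

Recall that $\beta_1$ is defined like $\beta$, but with $|\nu_{ij}-n_{ij}|$ in place of its square.

\begin{lemma}\label{lem:rigid}
There are $K\ge4$ and $C$ such that for every small $\theta>0$ there is $\eta>0$ with the following property. If $\beta_1(B_K)+\|\chi-Y\|_{L^1(B_K)}\le\eta$, then for some $|a|\le C\theta$
\[
\|\chi-Y^a\|_{L^1(B_1)}\le C\beta_1(B_K).
\]
\end{lemma}

\begin{proof}
Put $t:=\beta_1(B_K)$. Since $\beta\le2\beta_1$, Lemma~\ref{lem:circle} gives a circle of radius between $K/2$ and $K$ on which $\chi$ has exactly three jumps, within distance $\theta$ of those of $Y$. Let $u_{ij}=-u_{ji}$ be the value of $z\cdot n_{ij}$ at the $ij$-jump, so that $|u_{ij}|\le\theta$.

Consider the lines $\{z\cdot n_{ij}=s\}$ with $|s|<1$, oriented by $\tau_{ij}$. If $K$ is large, almost every such line leaves the disc bounded by our circle in phase $i$ when $s<u_{ij}$, and in phase $j$ when $s>u_{ij}$. Call the line \emph{bad} if, within $B_K$, it crosses a foreign interface or exits from phase $i$ or from phase $j$.

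Since $\tau_{ij}$ lies in the closure of $Y_i$, we have $n_{il}\cdot\tau_{ij}\le0$ for native $l\ne i$. Hence $(\nu_{il}\cdot\tau_{ij})_+\le|\nu_{il}-n_{il}|$, and the same holds with $j$ in place of $i$. By slicing, the set of bad $s$ has measure at most $Ct$. Let $\mathcal N$ be the union of the bad lines in the three directions. It meets any disc of radius $r$ in a set of area at most $Crt$.

Now follow the lines through a point of $B_1\setminus\mathcal N$ up to the circle. Almost every such point lies in a native phase, and if this phase is $i$, then the point lies in
\[
S_i:=\{z:\ z\cdot n_{ij}<u_{ij}\text{ for both native }j\ne i\}.
\]
The sectors $S_i$ are disjoint. Up to a null set, their complement is the possibly degenerate triangle $\Delta$ bounded by the three lines $\{z\cdot n_{ij}=u_{ij}\}$. It lies in $B_{C\theta}\subset B_1$, and hence in $\mathcal N$ up to a null set. Its angles are fixed, so
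\[
c\,(\operatorname{diam}\Delta)^2\le|\Delta|\le Ct\operatorname{diam}\Delta .
\]
Thus $\operatorname{diam}\Delta\le Ct$, and any vertex $a$ of $\Delta$ has the required property.
\end{proof}

\subsection{Proof of Lemma \ref{lem:examples}}

Argument for (1). The function $f$ is nondecreasing and strictly subadditive, which gives the strict triangle inequality. We claim that for every index $k$ and every probability vector $(\lambda_l)_{l\ne k}$
\begin{equation}\label{LSS}
\sum_{l,m}\lambda_l\lambda_m\sigma_{lm}^2<2\sum_l\lambda_l\sigma_{kl}^2 .
\end{equation}
The non-strict form of this inequality is familiar from the theory of nonnegatively curved spaces \cite{LS,Sturm}.

Let $x_l$ be the initial velocity of a minimizing geodesic from $o_k$ to $o_l$, normalized so that $r_l:=|x_l|=\dist(o_k,o_l)$. Toponogov's theorem gives $\dist(o_l,o_m)\le|x_l-x_m|$. With $f'$ denoting the right derivative, the function $\psi(r):=f(r)f'(r)/r$ is nonnegative and nonincreasing. It is the derivative of $s\mapsto f(\sqrt s)^2$ at $s=r^2$, so the latter function is concave. Moreover, $\psi(r)r^2<f(r)^2$. For $r_l\le r_m$ we obtain
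\begin{align*}
\sigma_{lm}^2&\le f(r_m)^2+\psi(r_m)\big(r_l^2-2x_l\cdot x_m\big)\\
&<\sigma_{km}^2+\sigma_{kl}^2-2\min\{\psi(r_l),\psi(r_m)\}\,x_l\cdot x_m .
\end{align*}
The matrix $\min\{\psi(r_l),\psi(r_m)\}\,x_l\cdot x_m$ is positive semidefinite, being the entrywise product of two such matrices. This proves \eqref{LSS}.

By compactness, \eqref{LSS} persists for the matrix $\sigma'$ obtained by lowering the foreign entries by a small $\varepsilon>0$. We now construct the points in \eqref{calib} one at a time, as in the proof of Kirszbraun's theorem. Suppose that points $p_l$ with $|p_{lm}|\le\sigma'_{lm}$ have been placed for some indices. Let $p_k$ minimize $\max_l(|p-p_l|^2-\sigma_{kl}'^2)$ over $p\in\R^2$. Then $p_k=\sum\lambda_lp_l$ for a probability vector supported on the indices that attain the maximum. The minimal value is therefore
\[
\sum_l\lambda_l\big(|p_k-p_l|^2-\sigma_{kl}'^2\big)=\frac12\sum_{l,m}\lambda_l\lambda_m|p_{lm}|^2-\sum_l\lambda_l\sigma_{kl}'^2\le0 .
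\]
So $p_k$ satisfies all constraints.

\medskip

Argument for (2). In this proof only, we assign points to the foreign phases as well:
\begin{gather*}
q_1=(-8,0),\quad q_2=(8,0),\quad q_3=(0,12),\\
q_4=(-1,2),\quad q_5=(0,4),\quad q_6=(1,2).
\end{gather*}
Call the native pairs and the seven pairs $14,24,45,16,26,56,35$ \emph{tight}. Let $\sigma^0_{lm}:=|q_{lm}|$ for tight pairs and $\sigma^0_{lm}:=|q_{lm}|+\kappa$ for the others. No three of the points are collinear, so the strict triangle inequality holds for small $\kappa>0$.

Put $q_\chi:=\sum_l\chi_lq_l$, and consider the nonnegative measure
\[
\mathcal X(A):=\int_{\Sigma\cap A}\big(\sigma^0_{lm}-q_{lm}\cdot\nu_{lm}\big).
\]
By \eqref{GG},
\begin{equation}\label{Xid}
\int_\Sigma\psi\sigma^0=\int\psi\,d\mathcal X-\int q_\chi\cdot\nabla\psi\,dz,\qquad\Hh^1(\Sigma\cap B_r)\le C\mathcal X(B_{2r})+Cr .
\end{equation}
For a compactly supported perturbation $\chi$ of $Y$, the energy difference equals $\mathcal X(\R^2)$.

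We claim that there is $\eta>0$ such that, for every such $\chi$ and $\Hh^1$-a.e.\ $x\in\Sigma^f$, some $r>0$ satisfies $\mathcal X(\overline B_r(x))\ge\eta r$. Assume this for the moment, and take the largest such $r$ for each $x$. By Vitali's lemma, there are disjoint discs among these, with radii $r_\alpha$, whose fivefold enlargements cover almost all of $\Sigma^f$. By \eqref{Xid} and the maximality of the radii,
\[
\Hh^1(\Sigma^f)\le C\sum_\alpha r_\alpha\le C\eta^{-1}\mathcal X(\R^2).
\]
So $Y$ is strictly minimizing for $\sigma^0$. It is then also strictly minimizing for the matrix $\sigma$ obtained by lowering all foreign entries by a sufficiently small positive amount.

For this $\sigma$ the junction is not calibrated. Indeed, each of $q_4,q_5,q_6$ lies in the interior of the triangle formed by its three tight neighbors. Choosing the weights first at $q_5$ and then at $q_4$ and $q_6$, we find $\omega_{lm}>0$ on the seven foreign tight pairs with $\sum_m\omega_{lm}q_{lm}=0$ for $l=4,5,6$. With the native points fixed, the convex function $\sum\omega_{lm}|p_{lm}|^2$ of $(p_4,p_5,p_6)$ is thus minimal at $p=q$. Hence the seven distances cannot all be shortened.

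It remains to prove the claim. At almost every $x\in\Sigma^f$, the ratio $\Hh^1(\Sigma^f\cap\overline B_r(x))/r$ tends to $2$ as $r\downarrow0$, and it tends to $0$ as $r\to\infty$. Suppose that the claim fails. We rescale by the largest radius at which this ratio is at least $\frac12$. This gives partitions $\chi^n$ with $\mathcal X_n(B_r)\le r/n$ for all $r$, whose foreign length is at least $\frac12$ in $\overline B_1$ and at most $r/2$ in $B_r$ for $r>1$.

By \eqref{Xid}, a subsequence converges in $L^1_{loc}$ to a partition $\chi$. By \eqref{Xid} and lower semicontinuity, the energy measures converge and $\mathcal X=0$ for $\chi$. The energy remains lower semicontinuous if a small multiple of the foreign length is added or subtracted. Hence the foreign length measures converge as well, and $\chi$ inherits both bounds on them.

Since $\mathcal X=0$, only tight pairs have interfaces, and $Dq_\chi=\sigma^0\,\nu\otimes\nu\,\Hh^1|_\Sigma$ is symmetric and positive semidefinite. Thus $q_\chi$ is the gradient of a convex function. This function is the maximum of affine functions $A_l$ with gradients $q_l$, and the phases are convex polygons.

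Some foreign phase is present. Every foreign phase is bounded, since otherwise its boundary would contain a ray, contrary to the bound $r/2$. A nonempty foreign phase therefore has at least three sides and borders on all three of its tight neighbors. It follows that $\Sigma_{24}$ and $\Sigma_{16}$ both have positive length.

But the segments $[q_2,q_4]$ and $[q_1,q_6]$ cross. So there are $s,s'\in(0,1)$ for which
\[
sA_2+(1-s)A_4-s'A_1-(1-s')A_6
\]
is constant. This function is positive at a generic point of $\Sigma_{24}$ and negative at a generic point of $\Sigma_{16}$, a contradiction. \qed

\end{document}
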